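\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Exact controllability for the SQG equation]{Global exact controllability for the surface quasi-geostrophic equation with subcritical dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the subcritical surface quasi-geostrophic equation on a closed surface can be steered from every $H^3$ state exactly onto every smooth trajectory, in any time and from any open control region. The main tool is a Carleman estimate for the linearized equation, which contains two different nonlocal operators.
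\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the exact controllability of the dissipative surface quasi-geostrophic (SQG) equation
\begin{equation}\label{eq:sqg}
\left\{\begin{aligned}
\partial_t\theta+\cR\theta\cdot\nabla\theta+\Lambda^\gamma\theta&=f+v&\qquad&\text{on }(0,T)\times\Gamma,\\
\theta(0)&=\theta_0&&\text{on }\Gamma.
\end{aligned}\right.
\end{equation}
Here $\Gamma$ is a closed, connected, oriented smooth Riemannian surface, such as the flat torus or the sphere. We write $\Lambda=(-\Delta)^{1/2}$, and $\cR\theta=\nabla^\perp\Lambda^{-1}\theta$ is the velocity, where $\perp$ is the rotation by a right angle. The order of the dissipation lies in the subcritical range
\[1<\gamma\le2.\]
The force $f$ is given, and the control $v$ must be supported in a prescribed open set $\omega\subset\Gamma$. The task is to reach, at time $T$, the state of a given uncontrolled solution.

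Equation \eqref{eq:sqg} governs the temperature on the boundary of a rotating stratified fluid, see \cite{CMT,HPGS}, and \cite{CW} for the subcritical solution theory. It is a dynamic boundary condition: the stream function is harmonic in the bulk $\Gamma\times(0,\infty)$, and, up to its mean, $\theta$ is the normal derivative of this function on $\Gamma$. Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $1<\gamma\le2$ and $T>0$, and let $\omega\subset\Gamma$ be open and nonempty. Let $f$ and $\bar\theta$ be smooth on $[0,T]\times\Gamma$, and assume that $\bar\theta$ solves the first equation in \eqref{eq:sqg} with $v=0$. Then for every $\theta_0\in H^3(\Gamma)$ there is a control $v\in L^2(0,T;H^3(\Gamma))$, supported in $[0,T]\times\omega$, such that \eqref{eq:sqg} has a unique solution
$\theta\in C([0,T];H^3(\Gamma))\cap L^2(0,T;H^{3+\gamma/2}(\Gamma))$ and
\[\theta(T)=\bar\theta(T).\]
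\end{theorem}

No smallness is assumed. Taking $f=\bar\theta=0$ gives global null controllability in arbitrarily short time.

For the Navier--Stokes equations on a closed surface, the corresponding theorem was proved by Coron and Fursikov \cite{CF}. For SQG the question has, to our knowledge, remained open, even locally and even for $\gamma=2$. Approximate controllability by forces that are not localized appears in \cite{RZZ}. The fractional heat equation is null controllable for $\gamma>1$ by \cite{MZ,Mi06}, but these spectral arguments do not allow for the transport terms in \eqref{eq:sqg}. For the heat equation with an integral term, null controllability was obtained in \cite{FLZ} for analytic kernels, and in \cite{Ol} under the Fattorini--Hautus test. The survey \cite{CCEM} discusses the difficulties that such terms cause for Carleman estimates.

These difficulties are present here. The adjoint of the linearization of \eqref{eq:sqg} at $\bar\theta$ is
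\begin{equation}\label{eq:adj}
L^*\ph=-\partial_t\ph-\cR\bar\theta\cdot\nabla\ph+\Lambda^\gamma\ph+\Lambda^{-1}(\nabla^\perp\bar\theta\cdot\nabla\ph).
\end{equation}
The last term is nonlocal, and its coefficient is neither analytic nor autonomous. Unlike the corresponding term for the Navier--Stokes vorticity, it does not solve a differential equation on $\Gamma$. Moreover, for $\gamma<2$ an observation of $\ph$ in $\omega$ reveals only the \emph{sum} of the two nonlocal terms in \eqref{eq:adj}.

One step of our approach parallels an idea of Maniar, Meyries and Schnaubelt \cite{MMS} for heat equations with dynamic boundary conditions. Their Carleman weight is constant on the boundary. The bulk then controls the boundary values up to a tangential gradient term, and this term is absorbed by the surface diffusion. We divide the work in a similar way. For $\gamma<2$ our weight is constant on $\Gamma$. The nonlocal operators, through which the bulk enters \eqref{eq:adj}, give access to all frequencies of $\ph$ below $\mu$, on the whole surface, at the cost $e^{C\mu}$. What is left is the tangential term $\mu^{-\gamma/2}\|\Lambda^{\gamma/2}\ph\|$, which the dissipation absorbs. For $\gamma=2$ the same frequency splitting is applied to $\nabla^\perp\bar\theta\cdot\nabla\ph$ and combined with a classical spatial weight.

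The low frequency estimate, Lemma~\ref{lem:ent}, has to separate the two nonlocal terms. Feizmohammadi, Krupchyk and Uhlmann \cite[Theorem~1.8]{FKU} discovered that such a separation is possible at the level of uniqueness, and called this the entanglement principle; see also \cite{FL}. Stability estimates for a single operator can be found in \cite{GR,RS}. We need a quantitative version for two operators with cost $e^{C\mu}$, which seems to be new.

From the Carleman estimate we deduce the null controllability of the linearized equation, and then local exact controllability by a time iteration. Large data are treated with Coron's return method \cite{Co,CF}. The flushing velocity required by this method is generated by a temperature supported in $\omega$, which is again possible because $\cR$ is nonlocal.

Section~\ref{sec:ivp} fixes the notation and collects the solution theory. Section~\ref{sec:carleman} contains the Carleman estimate, and Section~\ref{sec:control} the controllability results.

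\section{The initial value problem}\label{sec:ivp}

Throughout, $\Gamma$, $\gamma\in(1,2]$, $T$, $\omega$ and a smooth function $\bar\theta$ on $[0,T]\times\Gamma$ are fixed, and constants may depend on them. We put $\bar u=\cR\bar\theta$. This vector field is divergence free.

\subsection{Function spaces}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the bilinear pairing of $L^2(\Gamma)$, and $\|w\|_s=\|(1-\Delta)^{s/2}w\|$ for the norm of $H^s=H^s(\Gamma)$. Functions are real valued, except in the contour integrals of Lemma~\ref{lem:ent}. For a compact interval $I$ let
\[\E^s(I)=C(I;H^s)\cap L^2(I;H^{s+\gamma/2}),\qquad \E(I)=\E^3(I).\]
The space $H^{3-\gamma/2}$ is an algebra, and $\|z\|_{4-\gamma/2}\le\|z\|_3^{1-\vartheta}\|z\|_{3+\gamma/2}^\vartheta$ with $\vartheta=2/\gamma-1$. H\"older's inequality in time therefore gives
\begin{equation}\label{eq:bil}
\|\cR y\cdot\nabla z\|_{L^2(I;H^{3-\gamma/2})}\le C|I|^{1-1/\gamma}\,\|y\|_{\E(I)}\|z\|_{\E(I)}.
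\end{equation}
For divergence free $u$ we also have Kato's inequality \cite{Ka}
\begin{equation}\label{eq:kato}
|(u\cdot\nabla w,w)_{H^3}|\le C\|u\|_3\|w\|_3^2 .
\end{equation}
Indeed, the term with four derivatives on $w$ integrates to zero, and the others are estimated by means of $H^1\subset L^4$ and $H^2\subset L^\infty$.

\subsection{The operator $\Lambda$}
Let $P_\lambda$ be the orthogonal projection onto the eigenspace of $\Lambda$ for the eigenvalue $\lambda\ge0$, and set
\[\Pi_\mu=\sum_{\lambda\le\mu}P_\lambda,\qquad \Lambda^s=\sum_{\lambda>0}\lambda^sP_\lambda\quad(s\ne0).\]
After rescaling the metric, the time and $\theta$, we may assume that all positive eigenvalues are at least $1$. By Weyl's law, $[0,\mu]$ contains at most $C\mu^2$ eigenvalues for $\mu\ge1$.

We fix cutoff functions $\chi_0,\chi_1,\chi\in C_c^\infty(\omega)$ such that $\chi_0\not\equiv0$, $\chi_1=1$ on an open set $\omega_1\supset\supp\chi_0$, and $\chi=1$ near $\supp\chi_1$. Choose $d>0$ such that the closed $d$-neighborhood of $\supp\chi_0$ lies in $\omega_1$. Since waves travel with unit speed,
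\begin{equation}\label{eq:speed}
\supp\,\cos(r\Lambda)(\chi_0\phi)\subset\omega_1\qquad\text{for }|r|\le d,\ \phi\in C^\infty(\Gamma).
\end{equation}

The spectral inequality of Lebeau and Robbiano \cite{LR,JL} states that for each nonempty open $V\subset\Gamma$ there is $C$ with $\|w\|\le e^{C\mu}\|w\|_{L^2(V)}$ whenever $\mu\ge1$ and $w=\Pi_\mu w$. Such $w$ also satisfy $\|\chi_0w\|^2\le\|\chi_0w\|_{-7}\|\chi_0w\|_7\le C\mu^7\|\chi_0w\|_{-7}\|w\|$. Hence
\begin{equation}\label{eq:LR}
\|w\|\le e^{C\mu}\|\chi_0w\|_{-7}\qquad\text{if }w=\Pi_\mu w,\ \mu\ge1.
\end{equation}

\subsection{Existence and uniqueness of solutions}
The linearization of \eqref{eq:sqg} at $\bar\theta$ is
\[Ly=\partial_ty+\Lambda^\gamma y+\bar u\cdot\nabla y+\cR y\cdot\nabla\bar\theta,\]
and its formal adjoint is \eqref{eq:adj}. If $\bar\theta$ is an uncontrolled solution, then $\theta=\bar\theta+y$ solves \eqref{eq:sqg} if and only if $Ly+\cR y\cdot\nabla y=v$ and $y(0)=\theta_0-\bar\theta(0)$.

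\begin{proposition}\label{prop:wp}
Let $I=[t_0,t_1]\subset[0,T]$.
\begin{itemize}
\item[(a)] Let $s\ge0$, $y_0\in H^s$ and $F\in L^2(I;H^{s-\gamma/2})$. The problem $Ly=F$, $y(t_0)=y_0$ has a unique solution $y\in\E^s(I)$, and
\[\|y\|_{\E^s(I)}\le C\big(\|y_0\|_s+\|F\|_{L^2(I;H^{s-\gamma/2})}\big)\]
with $C$ independent of $I$. The same holds for $L^*$ with data at $t_1$. In particular, smooth final data yield smooth solutions of $L^*\ph=0$, and
\begin{equation}\label{eq:back}
\|\ph(t)\|\le C\|\ph(t')\|\qquad\text{for }t_0\le t\le t'\le t_1.
\end{equation}
\item[(b)] Let $y_0\in H^3$ and $F\in L^2(I;H^{3-\gamma/2})$. The problem $Ly+\cR y\cdot\nabla y=F$, $y(t_0)=y_0$ has a unique local solution of class $\E$. It extends to $I$ unless $\|y(t)\|_3$ becomes unbounded.
\end{itemize}
\end{proposition}

\begin{proof}
The lower order terms of $L$ and $L^*$ map $H^{s+1-\gamma/2}$ into $H^{s-\gamma/2}$, and $1-\gamma/2<\gamma/2$. By interpolation, the spatial parts of both operators satisfy G\aa rding's inequality in the triple $H^{s+\gamma/2}\subset H^s\subset H^{s-\gamma/2}$, uniformly in $t$. Thus (a) follows from Lions' theorem on variational evolution equations \cite[Chapter~3]{LM}. By (a) and \eqref{eq:bil}, the contraction principle applies to the problem in (b) on intervals whose length depends only on bounds for the data. This gives (b).
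\end{proof}

\section{The Carleman estimate}\label{sec:carleman}

We begin with the recovery of low frequencies from data in $\omega$. Part (a) of the next lemma is the quantitative entanglement principle. Part (b) is a variant of the known stability estimates for one operator, cf.\ \cite{RS}, and comes out of the same proof.

\begin{lemma}\label{lem:ent}
For real $a,b\in H^{-5}$ put $h=\Lambda^\gamma a+\Lambda b$ and
\[O=\|\chi_1a\|_{-5}+\|\chi_1b\|_{-5}+\|\chi_1h\|_{-7},\qquad N=\|a\|_{-5}+\|b\|_{-5}.\]
\begin{itemize}
\item[(a)] Let $1<\gamma<2$. For each $\e>0$ there is $C_\e$ such that for all $a$, $b$ and $\mu\ge1$,
\[\|(\Pi_\mu-P_0)a\|\le e^{C_\e\mu}O+\e N.\]
\item[(b)] Let $a=0$. There is $C$ such that for all $b$ and $\mu\ge1$,
\[\|\Pi_\mu b\|\le e^{C\mu}O+Ce^{-\mu}N.\]
\end{itemize}
\end{lemma}

\begin{proof}
Replace $a,b$ by $(1-\chi_1)a$ and $(1-\chi_1)b$. This changes the left-hand sides by at most $C\mu^5O$, and it increases $N$ and $O$ at most by a constant factor. So we may assume that $a=b=0$ on $\omega_1$. In case (b), all terms below that contain $\gamma$ are absent.

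\emph{Step 1. Reduction to one variable.}
Take $\phi\in C^\infty(\Gamma)$ with $\|\phi\|_7\le1$. For $r\in\R$ let $A(r)$, $B(r)$ and $Z(r)$ be the pairings of $a$, $b$ and $h$ with $\cos(r\Lambda)(\chi_0\phi)$. Thus
\[A(r)=\sum_\lambda a_\lambda\cos\lambda r,\qquad B(r)=\sum_\lambda b_\lambda\cos\lambda r,\qquad Z(r)=\sum_\lambda(\lambda^\gamma a_\lambda+\lambda b_\lambda)\cos\lambda r,\]
where $a_\lambda=\langle P_\lambda a,\chi_0\phi\rangle$ and $b_\lambda=\langle P_\lambda b,\chi_0\phi\rangle$ decrease rapidly. We have $|A|+|B|\le CN$ on $\R$, and \eqref{eq:speed} gives
\begin{equation}\label{eq:small}
A=B=0\quad\text{and}\quad|Z|\le CO\qquad\text{on }[-d,d].
\end{equation}
Write $s!=\int_0^\infty t^se^{-t}\,dt$ and $c_s=\pi^{-1}s!\sin(\pi s/2)$. For $0<s<2$ and $\lambda\ge0$,
\[\lambda^s\cos\lambda r=c_s\int_0^\infty\frac{2\cos\lambda r-\cos\lambda(r+\rho)-\cos\lambda(r-\rho)}{\rho^{1+s}}\,d\rho .\]
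We sum over $\lambda$ and use \eqref{eq:small} and the evenness of $A$ and $B$. For $|r|<d$ this yields
\begin{equation}\label{eq:Z}
Z(r)=-\int_d^\infty\big(c_\gamma A(\rho)k_\gamma(r,\rho)+c_1B(\rho)k_1(r,\rho)\big)\,d\rho,
\end{equation}
where $k_s(r,\rho)=(\rho+r)^{-1-s}+(\rho-r)^{-1-s}$. All complex powers are principal branches. From now on, $Z$ denotes the holomorphic extension of $Z|_{(-d,d)}$ to the slit plane
\[D=\C\setminus\{r\in\R:|r|\ge d\}\]
given by \eqref{eq:Z}. On every set with positive distance from the slits it is bounded by a multiple of $N$. By \eqref{eq:small} and the two-constants theorem, each compact $Q\subset D$ admits $C_Q$ and $\vartheta\in(0,1)$ with
\begin{equation}\label{eq:twoconst}
|Z|\le C_Q\,O^\vartheta N^{1-\vartheta}\qquad\text{on }Q.
\end{equation}

\emph{Step 2. Smallness of a resolvent expression.}
We define
\[E(z)=z(z^2-\Delta)^{-1}\big(\sin(\tfrac{\pi\gamma}2)z^\gamma a+zb\big),\qquad \Sigma=\{z\in\C\setminus\{0\}:\re z\ge|z|/20\}.\]
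Let $\mathcal H\subset D$ consist of two conjugate rays from the origin, oriented upwards. We take them so close to the negative axis that $\re(rz)\le-c|r||z|$ for all $r\in\mathcal H$ and $z\in\Sigma$, with some $c>0$. For $\rho\ge d$ and $z\in\Sigma$, Hankel's formula and Cauchy's theorem give
\[\frac1{2\pi i}\int_{\mathcal H}\frac{e^{rz}\,dr}{(\rho+r)^{1+s}}=\frac{z^se^{-\rho z}}{s!},\qquad \int_{\mathcal H}\frac{e^{rz}\,dr}{(\rho-r)^{1+s}}=0.\]
Furthermore,
\[\int_d^\infty e^{-\rho z}A(\rho)\,d\rho=\int_0^\infty e^{-\rho z}A(\rho)\,d\rho=\sum_\lambda\frac{z\,a_\lambda}{z^2+\lambda^2},\]
and likewise for $B$. So \eqref{eq:Z} and Fubini's theorem imply
\[\langle\chi_0E(z),\phi\rangle=\frac i2\int_{\mathcal H}e^{rz}Z(r)\,dr,\qquad z\in\Sigma.\]
Let $|z|\ge1/4$ and $K\ge1$. The part $|r|\ge Y$ of the integral is bounded by $CNe^{-cY|z|}$. We fix $Y=Y(K)$ such that this is at most $\frac12e^{-K|z|}N$ for all $|z|\ge 1/4$. On the part $|r|\le Y$ we use \eqref{eq:twoconst} and Young's inequality. Taking the supremum over $\phi$, we obtain
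\begin{equation}\label{eq:E}
\|\chi_0E(z)\|_{-7}\le e^{C_K|z|}O+e^{-K|z|}N\qquad\text{for }z\in\Sigma,\ |z|\ge\tfrac14 .
\end{equation}
In the rest of the proof, constants without the index $K$ do not depend on $K$.

\emph{Step 3. Proof of \textup{(a)}.}
Fix an eigenvalue $\lambda_0\ge1$. In the upper half plane, $E$ is meromorphic with poles at the points $i\lambda$. Consider the circle
\[\mathcal C:\quad z=\lambda_0(i+\zeta),\quad|\zeta|=\varrho .\]
By Weyl's law we can choose $\varrho\in[\frac12,\frac35]$ such that $\mathcal C$ has distance at least $c/\lambda_0$ from all points $i\lambda$. On $\mathcal C$ we have $\frac25\lambda_0\le\operatorname{Im}z\le|z|\le\frac85\lambda_0$. Hence $|z^2+\lambda^2|\ge 2c/5$ for all eigenvalues $\lambda$, and $\|E(z)\|_{-5}\le C\lambda_0^3N$.

Let $G(z)=\exp(K\lambda_0(\zeta+\zeta^2))$, and note that $\re(\zeta+\zeta^2)=x+2x^2-\varrho^2$ on $\mathcal C$, where $x=\re\zeta$. On the arc $x\le\frac1{10}$, convexity in $x$ gives $|G|\le e^{-K\lambda_0/10}$. The remaining arc lies in $\Sigma$. There $|G|\le e^{K\lambda_0}$, and we apply \eqref{eq:E} with $3K$ in place of $K$. It follows that
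\[w:=\frac1{\pi i}\oint_{\mathcal C}G(z)E(z)\,dz=\sum_{|\lambda-\lambda_0|<\varrho\lambda_0}G(i\lambda)P_\lambda\big(\sin(\tfrac{\pi\gamma}2)(i\lambda)^\gamma a+i\lambda b\big)\]
satisfies
\[\|\chi_0w\|_{-7}\le e^{C_K\lambda_0}O+C\lambda_0^4e^{-K\lambda_0/10}N.\]
Since $w=\Pi_{2\lambda_0}w$, inequality \eqref{eq:LR} turns this into a bound for $\|w\|$. Now $G(i\lambda_0)=1$ and $a,b$ are real, so that
\begin{equation}\label{eq:sep}
\re P_{\lambda_0}w=\tfrac12\sin(\pi\gamma)\,\lambda_0^\gamma P_{\lambda_0}a .
\end{equation}
As $\sin(\pi\gamma)\ne0$, we arrive at
\[\|P_{\lambda_0}a\|\le e^{C_K\lambda_0}O+e^{(C-K/10)\lambda_0}N.\]
We sum over $1\le\lambda_0\le\mu$. By Weyl's law, $\sum_{\lambda_0\ge1}e^{(C-K/10)\lambda_0}\le\e$ for large $K$, which proves (a).

\emph{Step 4. Proof of \textup{(b)}.}
Now $E(z)=z^2(z^2-\Delta)^{-1}b$ is even, so \eqref{eq:E} also holds on $-\Sigma$. Choose $\varrho\in[2\mu,3\mu]$ at distance at least $c/\mu$ from the eigenvalues. Then $\|E(z)\|_{-5}\le C\mu^2N$ for $|z|=\varrho$. On this circle the function $G(z)=e^{Kz^2/\mu}$ is bounded by $e^{9K\mu}$, and outside $\Sigma\cup(-\Sigma)$ it is bounded by $e^{-3K\mu}$. Using \eqref{eq:E} with $6K$, we see that
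\[w:=\frac1{2\pi i}\oint_{|z|=\varrho}G(z)E(z)\,\frac{dz}z=\sum_{\lambda<\varrho}e^{-K\lambda^2/\mu}P_\lambda b\]
satisfies $\|\chi_0w\|_{-7}\le e^{C_K\mu}O+C\mu^2e^{-3K\mu}N$. By \eqref{eq:LR},
\[\|\Pi_\mu b\|\le e^{K\mu}\|w\|\le e^{C_K\mu}O+e^{(C-2K)\mu}N.\]
Assertion (b) follows by fixing a large $K$.
\end{proof}

We denote the norm of $L^2(\R;H^s)$ by $\tn{\cdot}_s$, omit the index if $s=0$, and extend functions by zero in time. Set
\[q=\gamma\quad\text{if }\gamma<2,\qquad q=\tfrac98\quad\text{if }\gamma=2.\]
For the applications it is essential that $q>1$.

\begin{lemma}\label{lem:carleman}
There are constants $C,\mu_1\ge1$ and $c_*>0$ with the following property. For each $\mu\ge\mu_1$ there is $W\in C^\infty(\Gamma)$ with $1\le W\le e^{\mu/2}$ such that
\begin{equation}\label{eq:carleman}
\mu^q\tn{e^{-\alpha}W\ph}\le C\tn{e^{-\alpha}WL^*\ph}+e^{C\mu}\big(\tn{e^{-\alpha}\chi\ph}_{-3}+\tn{e^{-\alpha}\chi L^*\ph}_{-3}\big)
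\end{equation}
for all $\ph\in C_c^\infty((0,T)\times\Gamma)$ and all $\alpha\in C^\infty([0,T])$ with $|\alpha'|\le c_*\mu^q$. If $\gamma<2$, then $W=1$.
\end{lemma}

\begin{proof}
We increase $\mu_1$ finitely many times without further notice.

\emph{Step 1. Removing the time weight.}
Since $\alpha$ is constant on $\Gamma$, it commutes with the nonlocal operators, and
\[L^*(e^{-\alpha}\ph)=e^{-\alpha}L^*\ph+\alpha'e^{-\alpha}\ph.\]
So it suffices to prove \eqref{eq:carleman} for $\alpha=0$. The general case follows by applying this estimate to $e^{-\alpha}\ph$ and choosing $c_*$ small. Let $\alpha=0$ and put
\[F=L^*\ph,\qquad g=\nabla^\perp\bar\theta\cdot\nabla\ph,\qquad \cO=\tn{\chi\ph}_{-3}+\tn{\chi F}_{-3},\qquad R=\tn F+\tn\ph .\]
Then $\tn g_{-1}\le C\tn\ph$ and
\begin{equation}\label{eq:sum}
\Lambda^\gamma\ph+\Lambda^{-1}g=F+\partial_t\ph+\bar u\cdot\nabla\ph .
\end{equation}

\emph{Step 2. The low frequencies.}
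Let $J$ be the Fourier projection in $t$ onto the frequencies in $[-e^\mu,e^\mu]$. It preserves real functions and commutes with all time independent operators on $\Gamma$. By \eqref{eq:sum} we have $\tn{\partial_t\ph}_{-2}+\tn{\partial_tg}_{-3}\le CR$. Therefore
\begin{equation}\label{eq:J}
\tn{\Pi_\mu(1-J)\ph}+\tn{\Pi_\mu(1-J)g}\le C\mu^3e^{-\mu}R.
\end{equation}

Let $\gamma<2$. For each $t\in\R$ we apply Lemma~\ref{lem:ent}(a) to $a=\Lambda^2J\ph(t)$ and $b=Jg(t)$. By \eqref{eq:sum},
\[h=-\Delta J(F+\partial_t\ph+\bar u\cdot\nabla\ph).\]
The spatial operators on the right are local, $\chi=1$ near $\supp\chi_1$, and $J\partial_t$ has norm at most $e^\mu$. Hence the quantities $O$ and $N$ of the lemma satisfy
\begin{equation}\label{eq:ON}
\|O\|_{L^2(\R)}\le Ce^\mu\cO,\qquad\|N\|_{L^2(\R)}\le C\tn\ph .
\end{equation}
All positive eigenvalues are at least $1$, so the lemma and \eqref{eq:J} give
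\begin{equation}\label{eq:low1}
\tn{(\Pi_\mu-P_0)\ph}\le e^{C_\e\mu}\cO+C\e\tn\ph+C\mu^3e^{-\mu}R .
\end{equation}

If $\gamma=2$, we take $a=0$ and $b=Jg(t)$ instead. Then $h=-\Delta J(F+\partial_t\ph+\Delta\ph+\bar u\cdot\nabla\ph)$, and \eqref{eq:ON} holds again. Lemma~\ref{lem:ent}(b) and \eqref{eq:J} yield
\begin{equation}\label{eq:low2}
\tn{\Pi_\mu g}\le e^{C\mu}\cO+C\mu^3e^{-\mu}R .
\end{equation}

\emph{Step 3. Absorbing the tangential term for $\gamma<2$.}
Since $P_0\ph$ is constant on $\Gamma$, we have $\|\ph\|\le C\|\chi\ph\|_{-3}+C\|\ph-P_0\ph\|$. Moreover, $\|(1-\Pi_\mu)\ph\|\le\mu^{-\gamma/2}\|\Lambda^{\gamma/2}\ph\|$. Fixing a small $\e$ in \eqref{eq:low1}, we deduce
\begin{equation}\label{eq:tang}
\tn\ph\le e^{C\mu}\cO+C\mu^{-\gamma}\tn F+C\mu^{-\gamma/2}\tn{\Lambda^{\gamma/2}\ph}.
\end{equation}
The last summand corresponds to the tangential gradient term of \cite{MMS}, and it is likewise controlled by the equation on the surface. We multiply \eqref{eq:sum} by $\ph$ and integrate. The time derivative and the transport term drop out, so that
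\[\tn{\Lambda^{\gamma/2}\ph}^2\le\tn F\,\tn\ph+C\tn\ph^2 .\]
By Young's inequality, the last summand in \eqref{eq:tang} is at most $\frac12\tn\ph+C\mu^{-\gamma}\tn F$. This proves \eqref{eq:carleman} with $W=1$.

\emph{Step 4. The local part for $\gamma=2$.}
This step is the classical computation of \cite{FI} with a time independent weight. Take $\eta\in C^\infty(\Gamma)$ whose critical points all lie in $\omega_1$. It is obtained by composing a Morse function with a diffeomorphism. For $\kappa\ge1$ set
\[\beta=e^{\kappa\eta},\qquad\tau=\mu^{3/4},\qquad W=e^{\tau\beta},\qquad w=W\ph,\qquad m=\kappa^2\beta|\nabla\eta|^2 .\]
Then $W\Delta W^{-1}=M_1+M_2$, where $M_1=-2\tau\nabla\beta\cdot\nabla-\tau\Delta\beta$ is skew-symmetric and $M_2=\Delta+\tau^2|\nabla\beta|^2$ is symmetric. Using $\int\langle M_2w,\partial_tw\rangle\,dt=0$ and $\|M_2w+\tau mw\|^2\ge0$, and then integrating by parts, we obtain
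\begin{align*}
\tn{W(\partial_t+\Delta)\ph}^2&\ge2\int\langle M_2w,M_1w-\tau mw\rangle\,dt-\tau^2\tn{mw}^2\\
&\ge\tau\iint\big[4\nabla^2\beta(\nabla w,\nabla w)+2m|\nabla w|^2\big]\\
&\qquad+\tau^3\iint\big[4\nabla^2\beta(\nabla\beta,\nabla\beta)-2m|\nabla\beta|^2\big]w^2-C_\kappa\tau^2\tn w^2 .
\end{align*}
Since $\nabla^2\beta=\kappa^2\beta\,\nabla\eta\otimes\nabla\eta+\kappa\beta\nabla^2\eta$, the two brackets are bounded from below by $(2\kappa^2|\nabla\eta|^2-C\kappa)\beta$ times $|\nabla w|^2$ and $|\nabla\beta|^2$, respectively. We fix $\kappa$ such that this factor is positive on $\Gamma\setminus\omega_1$. For large $\mu$ we then have $1\le W\le e^{\mu/2}$ and
\begin{equation}\label{eq:class}
\tau^{3/2}\tn{W\ph}+\tau^{1/2}\tn{W\nabla\ph}\le C\tn{W(\partial_t+\Delta)\ph}+e^\mu\tn{\chi\ph}_1 .
\end{equation}
The identity $\tn{(\partial_t+\Delta)\ph}^2=\tn{\partial_t\ph}^2+\tn{\Delta\ph}^2$, equation \eqref{eq:sum} and interpolation give $\tn\ph_2\le CR$. Consequently,
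\begin{equation}\label{eq:interp}
e^\mu\tn{\chi\ph}_1\le Ce^\mu\cO^{1/5}R^{4/5}\le Ce^{5\mu}\cO+R .
\end{equation}

\emph{Step 5. The nonlocal term for $\gamma=2$.}
We first show, by Davies' method \cite{Da}, that
\begin{equation}\label{eq:davies}
\|We^{-s\Delta^2}y_0\|\le C\|Wy_0\|\qquad\text{for }0\le s\le\tau^{-4}.
\end{equation}
The function $y(s)=We^{-s\Delta^2}y_0$ satisfies
\[\tfrac12\tfrac d{ds}\|y\|^2=-\langle(M_2+M_1)y,(M_2-M_1)y\rangle=\|M_1y\|^2-\|M_2y\|^2 .\]
Here $\|M_1y\|^2\le C\tau^2\|y\|_1^2\le C\tau^2\|M_2y\|\,\|y\|+C\tau^4\|y\|^2$. So the derivative is at most $C\tau^4\|y\|^2$, and \eqref{eq:davies} follows.

The function $g=\operatorname{div}(\ph\nabla^\perp\bar\theta)$ has mean zero. With $c_0^{-1}=\int_0^\infty e^{-s^4}ds$ we can thus write
\[\Lambda^{-1}g=c_0\int_0^{1/\tau}e^{-s^4\Delta^2}g\,ds+c_0\int_{1/\tau}^\infty e^{-s^4\Delta^2}g\,ds=:g_1+g_2 .\]
By \eqref{eq:davies}, $\tn{Wg_1}\le C\tau^{-1}\tn{W\nabla\ph}$. The spectral multiplier defining $g_2$ is bounded by $\lambda^{-1}e^{-\lambda^4/\tau^4}$. This is at most $1$ for $\lambda\ge1$, and at most $\lambda^{-1}e^{-\mu}$ for $\lambda>\mu$. Hence \eqref{eq:low2} gives
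\[\tn{Wg_2}\le e^{\mu/2}\big(\tn{\Pi_\mu g}+Ce^{-\mu}\tn\ph\big)\le e^{C\mu}\cO+CR .\]
We now insert $(\partial_t+\Delta)\ph=g_1+g_2-F-\bar u\cdot\nabla\ph$ and \eqref{eq:interp} into \eqref{eq:class}. Since $W\ge1$, the result is
\[\tau^{3/2}\tn{W\ph}+\tau^{1/2}\tn{W\nabla\ph}\le C\big(\tn{WF}+\tn{W\ph}+\tn{W\nabla\ph}\big)+e^{C\mu}\cO .\]
The second and third terms on the right are absorbed, and $\tau^{3/2}=\mu^{9/8}$.
\end{proof}

\begin{remark}
For $\gamma=1$ the factor $\sin(\pi\gamma)$ in \eqref{eq:sep} vanishes, and for $\gamma\le1$ the gain $\mu^\gamma$ is too weak to compensate for the cost $e^{C\mu}$. In fact, Theorem~\ref{thm:linear} below is false for $0<\gamma\le1$. Take $\Gamma=\mathbb T^2$, $\bar\theta=0$ and $\omega\subset I\times\mathbb T$ for a short arc $I$. Averaging over the second variable would give the null controllability of $\partial_t+\Lambda^\gamma$ on $\mathbb T$ from $I$, which Koenig \cite{Ko17,Ko20} has disproved. We make no claim about the nonlinear equation with $\gamma\le1$.
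\end{remark}

\section{Controllability of the linear and nonlinear problems}\label{sec:control}

From now on $p=1/(q-1)$.

\subsection{The linear problem}
The Carleman estimate first yields an observability inequality on each subinterval of $[0,T]$, with an explicit dependence on its length.

\begin{proposition}\label{prop:obs}
There is $C>0$ such that for every interval $[t_0,t_1]\subset[0,T]$ of length $\ell>0$, all smooth solutions of $L^*\ph=0$ on this interval satisfy
\[\|\ph(t_0)\|^2\le\exp(C\ell^{-p})\int_{t_0}^{t_1}\|\chi\ph\|_{-3}^2\,dt .\]
\end{proposition}

\begin{proof}
Let $t_*$ be the midpoint of the interval. Choose $\zeta\in C_c^\infty(t_0,t_1)$ with $0\le\zeta\le1$, $|\zeta'|\le C/\ell$, and $\zeta=1$ for $|t-t_*|\le\ell/4$. For a parameter $B\ge1$ put
\[\mu=(B/\ell)^p,\qquad\nu=c_*\mu^q,\qquad\alpha(t)=\log\cosh(\nu(t-t_*)).\]
Then $|\alpha'|\le\nu$ and $\nu\ell=c_*B\mu$. We take $B$ so large that $\mu\ge\mu_1$ and $\nu\ell\ge4$ for all $\ell\le T$. Note that $1/\ell\le\mu$.

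We apply Lemma~\ref{lem:carleman} to $\zeta\ph$, for which $L^*(\zeta\ph)=-\zeta'\ph$. On $\supp\zeta'$ we have $e^{-\alpha}\le2e^{-\nu\ell/4}$. For $|t-t_*|\le1/\nu$ we have $\zeta e^{-\alpha}\ge\frac12$. Together with \eqref{eq:back} and $1\le W\le e^{\mu/2}$, this gives
\[\|\ph(t_0)\|^2\le e^{C_1\mu}\Big(\int_{t_0}^{t_1}\|\chi\ph\|_{-3}^2\,dt+e^{-c_*B\mu/2}\|\ph(t_1)\|^2\Big),\]
where $C_1$ is independent of $B$ and of the interval. Fix $B\ge4C_1/c_*$ and set $C_2=C_1B^p$. Then
\begin{equation}\label{eq:tele}
e^{-C_2\ell^{-p}}\|\ph(t_0)\|^2-e^{-2C_2\ell^{-p}}\|\ph(t_1)\|^2\le\int_{t_0}^{t_1}\|\chi\ph\|_{-3}^2\,dt .
\end{equation}
We conclude with Miller's telescoping argument \cite{Mi10}. Divide $[t_0,t_1)$ into consecutive intervals of lengths $\ell_j=(1-2^{-1/p})2^{-j/p}\ell$, $j\ge0$, so that $\ell_{j+1}^{-p}=2\ell_j^{-p}$. Adding \eqref{eq:tele} over these intervals leaves $e^{-C_2\ell_0^{-p}}\|\ph(t_0)\|^2$ on the left.
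\end{proof}

\begin{theorem}\label{thm:linear}
Let $I=[t_0,t_1]\subset[0,T]$ have length $\ell>0$, and let $y_0\in L^2(\Gamma)$. There is a control $v$, supported in $I\times\supp\chi$, such that the solution of $Ly=v$, $y(t_0)=y_0$ satisfies $y(t_1)=0$ and
\[\|v\|_{L^2(I;H^3)}\le\exp(C\ell^{-p})\|y_0\| .\]
The constant $C$ does not depend on $I$ and $y_0$.
\end{theorem}

\begin{proof}
Let $\ph$ range over the smooth solutions of $L^*\ph=0$ on $I$. By Proposition~\ref{prop:obs}, the map $\chi\ph\mapsto-\langle y_0,\ph(t_0)\rangle$ is a well-defined functional on a subspace of $L^2(I;H^{-3})$, of norm at most $\exp(C\ell^{-p})\|y_0\|$. By the Hahn--Banach theorem it is represented by some $\tilde v\in L^2(I;H^3)$ with the same bound. For $v=\chi\tilde v$ we get
\[\langle y(t_1),\ph(t_1)\rangle=\langle y_0,\ph(t_0)\rangle+\int_I\langle v,\ph\rangle\,dt=0 .\]
Since $\ph(t_1)\in C^\infty(\Gamma)$ is arbitrary, $y(t_1)=0$.
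\end{proof}

\subsection{The nonlinear problem}
The local result follows from Theorem~\ref{thm:linear} by a time iteration of a known type, see \cite{LTT,Ma}.

\begin{proposition}\label{prop:local}
There is $\e_0>0$ with the following property. For all $t_0\in[0,T/2]$ and $\|y_0\|_3\le\e_0$ there is $v\in L^2(t_0,T;H^3)$, supported in $[t_0,T]\times\supp\chi$, such that
\[Ly+\cR y\cdot\nabla y=v,\qquad y(t_0)=y_0\]
has a solution $y\in\E([t_0,T])$ with $y(T)=0$.
\end{proposition}

\begin{proof}
Divide $[t_0,T)$ into consecutive intervals $I_j=[t_j,t_{j+1}]$ of lengths $(1-\varrho)\varrho^j(T-t_0)$, where $\varrho=(2/3)^{1/p}$. Suppose that $y$ has been constructed up to $t_j$, and put $e_j=\|y(t_j)\|_3$. Theorem~\ref{thm:linear} and Proposition~\ref{prop:wp}(a) provide $v_j$ and $z$ on $I_j$ with $Lz=v_j$, $z(t_j)=y(t_j)$, $z(t_{j+1})=0$ and
\[\|z\|_{\E(I_j)}+\|v_j\|_{L^2(I_j;H^3)}\le K_je_j,\qquad K_j=\exp\big(C_3(\tfrac32)^j\big).\]
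Here $C_3$ is independent of $j$ and $t_0$. We look for $y=z+r$ on $I_j$, where
\[Lr=-\cR(z+r)\cdot\nabla(z+r),\qquad r(t_j)=0 .\]
By \eqref{eq:bil} and Proposition~\ref{prop:wp}(a), there are uniform constants $\e_1>0$ and $C_4\ge1$ such that for $K_je_j\le\e_1$ the contraction principle gives a solution with
\[\|r\|_{\E(I_j)}\le C_4\|z\|_{\E(I_j)}^2\le\|z\|_{\E(I_j)}.\]
In this case $e_{j+1}\le C_4K_j^2e_j^2$.

Choose $S\ge4C_3+2\log C_4$ with $e^{C_3-S}\le\e_1$, and let $\e_0=e^{-S}$. By induction, $e_j\le\exp(-S(\frac32)^j)$ and $K_je_j\le\e_1$ for all $j$. Since $\sum_jK_je_j<\infty$, the pieces join to functions $y$ and $v$ with the asserted properties.
\end{proof}

To handle large data we need a temperature supported in $\omega$ whose velocity carries every point of $\Gamma$ through $\omega$. Its construction uses the strong approximation property of nonlocal operators found in \cite{DSV}, which we derive by duality as in \cite{GSU}.

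\begin{lemma}\label{lem:flush}
There is $\Theta\in C_c^\infty((0,1)\times\omega)$ such that the flow $\Phi_s$ of $U=\cR\Theta$, with $\Phi_0=\mathrm{id}$, has the following property. For each $x\in\Gamma$ there is $s\in(0,1)$ with $\Phi_s(x)\in\omega$.
\end{lemma}

\begin{proof}
\emph{Step 1.}
We may assume that $Q=\Gamma\setminus\omega$ is nonempty. We claim that for each $\Psi\in C^\infty(\Gamma)$, the field $\nabla^\perp\Psi$ is a uniform limit on $Q$ of fields $\cR w$ with $w\in C_c^\infty(\omega)$. Let $\mathfrak m$ be a continuous functional on the continuous vector fields over $Q$ that annihilates all these $\cR w$. The formula $\langle b,\phi\rangle=\mathfrak m(\nabla^\perp\phi)$ defines $b\in H^{-3}$ with $b=0$ and $\Lambda^{-1}b=0$ on $\omega$. Hence also $\Lambda b=-\Delta\Lambda^{-1}b=0$ on $\omega$. Letting $\mu\to\infty$ in Lemma~\ref{lem:ent}(b), we find $b=0$. Thus $\mathfrak m(\nabla^\perp\Psi)=0$, and the Hahn--Banach theorem gives the claim.

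\emph{Step 2.}
Let $x\in Q$, and let $c:[0,1]\to\Gamma$ be a minimizing geodesic from $x$ to a point of $\omega$. It is an integral curve of $\nabla^\perp\Psi$ if, near $c$, the function $\Psi$ is a suitable multiple of the signed distance to a slight extension of $c$. Take $w\in C_c^\infty(\omega)$ with $|\cR w-\nabla^\perp\Psi|\le\e$ on $Q$. If the integral curve of $\cR w$ from $x$ stayed in $Q$ on $[0,1]$, then by Gronwall's lemma it would end within distance $C\e$ of $c(1)\in\omega$. This is impossible for small $\e$. So this curve meets $\omega$, and so do the curves from all nearby points. For $x\in\omega$ the same holds with any $w$.

By compactness there are $w_1,\dots,w_n\in C_c^\infty(\omega)$ such that each point is carried into $\omega$, within unit time, by one of the fields $\cR w_j$. Choose $\sigma_j\in C_c^\infty(\frac{j-1}n,\frac jn)$ with range $[0,1]$, and put $\Theta(s)=\sum_j\sigma_j'(s)w_j$. On the $j$-th interval, $\Phi_s$ is the flow of $\cR w_j$ at time $\sigma_j(s)$. So $\Theta$ has the required property.
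\end{proof}

\begin{proposition}\label{prop:approx}
Let $f$ be smooth, $\theta_0\in H^3$, $\theta_1\in C^\infty(\Gamma)$ and $\e\in(0,1)$. For all sufficiently small $\delta>0$ there is $v\in C_c^\infty((0,\delta)\times\omega)$ such that \eqref{eq:sqg} has a solution $\theta\in\E([0,\delta])$ with $\|\theta(\delta)-\theta_1\|_3\le\e$.
\end{proposition}

\begin{proof}
Let $\Theta$, $U$ and $\Phi_s$ be as in Lemma~\ref{lem:flush}. For $\sigma\in(0,1)$, to be fixed below, choose a smooth $\tilde\theta_0$ with $\|\tilde\theta_0-\theta_0\|_3\le\sigma$.

\emph{Step 1.}
By compactness there are a finite smooth partition of unity $(\pi_j)$ on $\Gamma$ and functions $\zeta_j\in C_c^\infty(0,1)$ of integral $1$ such that $\Phi_s(\supp\pi_j)\subset\omega$ for $s\in\supp\zeta_j$. Define $w\in C_c^\infty((0,1)\times\omega)$ by
\[w(s)\circ\Phi_s=\sum_j\zeta_j(s)\,\pi_j\,\Big(\theta_1\circ\Phi_1-\tilde\theta_0+\int_0^1(\Lambda^\gamma\Theta(s'))\circ\Phi_{s'}\,ds'\Big).\]
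Integration along the flow shows that the smooth solution of
\[\partial_sz+U\cdot\nabla z+\Lambda^\gamma\Theta=w,\qquad z(0)=\tilde\theta_0\]
satisfies $z(1)=\theta_1$.

\emph{Step 2.}
For $0\le t\le\delta$ we set, evaluating the right-hand sides at $s=t/\delta$,
\[\theta_\delta(t)=\delta^{-1}\Theta+z,\qquad v(t)=\delta^{-2}(\partial_s\Theta+U\cdot\nabla\Theta)+\delta^{-1}(\cR z\cdot\nabla\Theta+w).\]
Then $v\in C_c^\infty((0,\delta)\times\omega)$, $\theta_\delta(0)=\tilde\theta_0$ and $\theta_\delta(\delta)=\theta_1$. The function $\theta=\theta_\delta+r$ solves \eqref{eq:sqg} if and only if $r(0)=\theta_0-\tilde\theta_0$ and
\[\partial_tr+\Lambda^\gamma r+\cR(\theta_\delta+r)\cdot\nabla r+\cR r\cdot\nabla\theta_\delta=f(t)-(\cR z\cdot\nabla z+\Lambda^\gamma z)(t/\delta).\]
Proposition~\ref{prop:wp}(b), with $\theta_\delta$ in place of $\bar\theta$, gives a local solution. The right-hand side is bounded in $H^3$ uniformly in $\delta$. We take the $H^3$ scalar product with $r$ and use \eqref{eq:kato} and $\|\cR r\cdot\nabla\theta_\delta\|_3\le C\|r\|_3\|\theta_\delta\|_4$. As long as $\|r\|_3\le1$, we obtain
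\[\tfrac d{dt}\|r\|_3^2\le(C_\Theta\delta^{-1}+C_z)\|r\|_3^2+C_z,\qquad\text{hence}\qquad\|r(t)\|_3^2\le e^{C_\Theta+C_z\delta}(\sigma^2+C_z\delta).\]
Neither constant depends on $\delta$, and $C_\Theta$ does not depend on $\sigma$. We fix $\sigma$ with $e^{C_\Theta}\sigma^2\le\e^2/2$. For all small $\delta$ the last bound is then at most $\e^2<1$. So $r$ exists on $[0,\delta]$ and $\|r(\delta)\|_3\le\e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\e_0\in(0,1)$ be as in Proposition~\ref{prop:local}. We apply Proposition~\ref{prop:approx} with $\theta_1=\bar\theta(0)$ and $\e=\e_0/2$. We take $\delta\le T/2$ so small that also $\|\bar\theta(\delta)-\bar\theta(0)\|_3\le\e_0/2$. This gives a controlled solution on $[0,\delta]$ with $\|\theta(\delta)-\bar\theta(\delta)\|_3\le\e_0$. On $[\delta,T]$ we continue it as $\theta=\bar\theta+y$, where $y$ and the control come from Proposition~\ref{prop:local}. Then $\theta\in\E([0,T])$ and $\theta(T)=\bar\theta(T)$. Uniqueness follows from Proposition~\ref{prop:wp}(b).
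\end{proof}

\end{document}
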